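\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
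\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PSI}{\underline{\psi}}
\newcommand{\App}{\mathcal{A}(\PSI)}
\DeclareMathOperator{\dnm}{dnm}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ball}{Bx}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Duffin--Schaeffer for power residue classes]{The Duffin--Schaeffer conjecture for power residue classes in number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Palmer extended the Duffin--Schaeffer theorem to all number fields. His approximating functions depend only on the denominator, and are subject to a density condition and a boundedness condition.

We remove both conditions, and allow the function to depend also on the $k$-th power residue class of the numerator, for any fixed $k$. For $k\geq2$ this strengthens the Koukoulopoulos--Maynard theorem even over $\Q$. It becomes false if $k$ may grow with the denominator, however slowly.

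We also count the approximations, with a power saving in the error term. For quadratic residue classes the exponent in the error term is $3/4+\eps$, and we show that $3/4$ is best possible.
\end{abstract}

\maketitle

The following statement was conjectured by Duffin and Schaeffer in 1941 (\cite{DS}), and proved almost eighty years later.

\begin{theorem*}[Koukoulopoulos \& Maynard, \cite{KM}] Let $\psi:\N\to\R_{\geq0}$ be such that $\sum_q\psi(q)\varphi(q)/q=\infty$. Then for almost every real $x$, infinitely many reduced fractions $a/q$ satisfy $|x-a/q|\leq\psi(q)/q$.
\end{theorem*}

Duffin and Schaeffer had obtained this under the extra hypothesis
\begin{equation}\label{eq:classical}
\limsup_{R\to\infty}\frac{\sum_{q\leq R}\psi(q)\varphi(q)/q}{\sum_{q\leq R}\psi(q)}>0.
\end{equation}
Since \cite{KM}, an asymptotic formula for the number of solutions has been found by Aistleitner, Borda and Hauke (\cite{ABH}), and its error term has been brought down to almost the square root of the main term by Koukoulopoulos, Maynard and Yang (\cite{KMY}). A shorter proof of the conjecture is given in \cite{HVW}.

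Two extensions of the 1941 theorem concern us here. Palmer (\cite{Palmer}) replaced $\Q$ by an arbitrary number field. Adiceam (\cite{Adiceam}), working over $\Q$, confined the numerators to a coset of a subgroup of $(\Z/q\Z)^\times$, such as the subgroup of $k$-th powers. Both keep a hypothesis of the same kind as \eqref{eq:classical}. For power residues this is a heavy restriction, since for a typical large $q$ only a vanishing proportion of the reduced residues are $k$-th powers.

We treat number fields and power residues together, and assume nothing but the divergence of the relevant series.

The main result is Theorem \ref{thm:main}, stated in \S\ref{sec:setup}. In \S\ref{sec:structure} we prove a lemma which reduces bilinear estimates to structured sets of denominators, and in \S\ref{sec:characters} we bound some character sums. These are combined in \S\ref{sec:overlap} to give an overlap estimate, from which Theorem \ref{thm:main} is deduced in \S\ref{sec:mainproof}. The examples showing sharpness are in \S\ref{sec:sharp}.

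\emph{Notation.} Ideals are non-zero, and integral unless stated otherwise. We write $(\fa,\fb)$ and $[\fa,\fb]$ for the greatest common divisor and least common multiple. The letter $\fp$ denotes a prime ideal, and $p=\Nm\fp$ its norm. A \emph{dyadic} number is an integral power of $2$, and $e(x)=e^{2\pi ix}$. Estimates containing $\eps$ hold for all small $\eps>0$. Implied constants may depend on the field, on $k$, on $\eps$, and on fixed exponents and smooth cut-offs.

\tableofcontents

\section{Setup and main result}\label{sec:setup}

We first recall what is known in number fields, and then enlarge the class of approximating functions.

\subsection{Existing results}
Let $K$ be a number field of degree $n$, with ring of integers $\OK_K$, different $\fD$ and Euler function $\Phi$. Let $\Sigma$ consist of the real embeddings of $K$ and one from each pair of complex embeddings, and put $d_\rho=1$ or $2$ accordingly. We view $K$ inside $K_\infty=\prod_{\rho\in\Sigma}K_\rho$, and scale Lebesgue measure $\lambda$ so that a fundamental domain $D_K$ for $\OK_K$ has measure $1$. For $r\in\R_{\geq0}^\Sigma$, put
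\[
\Ball(r)=\{z\in K_\infty:|z_\rho|\leq r_\rho\text{ for all }\rho\},\qquad |r|=\prod_{\rho}r_\rho^{d_\rho},
\]
where $|z_\rho|$ is the Euclidean absolute value. The denominator of $\gamma\in K$ is the ideal $\dnm\gamma=\{a\in\OK_K:a\gamma\in\OK_K\}$.

Following work of Cantor (\cite{Cantor}) on Khinchin's theorem and of Nakada and Wagner (\cite{NW}) on imaginary quadratic fields, Palmer proved the following.

\begin{theorem}[Theorem 1.2, \cite{Palmer}]\label{thm:palmer}
Attach to each ideal $\fn$ a vector $\PSI(\fn)\in\R_{\geq0}^\Sigma$, and put $\Psi(\fn)=|\PSI(\fn)|$. Suppose that $\sum_\fn\Phi(\fn)\Psi(\fn)=\infty$, and that
\begin{equation}\label{eq:extra}
\limsup_{R\to\infty}\frac{\sum_{\Nm\fn\leq R}\Phi(\fn)\Psi(\fn)}{\sum_{\Nm\fn\leq R}\Nm(\fn)\Psi(\fn)}>0,\qquad \psi_\rho(\fn)\leq\tfrac12\Nm(\fn)^{-1/\#\Sigma}\quad(\rho\in\Sigma).
\end{equation}
Then almost every $\x\in D_K$ lies in $\gamma+\Ball(\PSI(\dnm\gamma))$ for infinitely many $\gamma\in K$.
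\end{theorem}

In \cite{PalmerVaaler} he replaced \eqref{eq:extra} by the bound $\psi_\rho(\fn)\ll\Nm(\fn)^{-2/\#\Sigma}$ and a condition on the relative sizes of the $\psi_\rho$.

\subsection{Diophantine approximation by power residue classes}
The group $\cU=\prod_\fp\OK_\fp^\times$ acts by multiplication on
\[
\Gamma=K/\OK_K=\bigoplus_\fp K_\fp/\OK_\fp,
\]
and its orbits are the sets $\Gamma_\fn=\{\gamma:\dnm\gamma=\fn\}$. Fix $k\in\N$. The orbits of the subgroup $\cU^k$ of $k$-th powers will be called \emph{$k$-th power classes}. Each class in $\Gamma_\fn$ has $\Phi_k(\fn)$ elements, where $\Phi_k(\fn)$ is the number of $k$-th powers in $(\OK_K/\fn)^\times$. For $K=\Q$, the reduced fractions $a/q$ and $a'/q$ are in the same class if and only if $a'\equiv ab^k\pmod q$ for some $b$.

A function on $\Gamma$ is \emph{$k$-invariant} if it is constant on each $k$-th power class. Given such a function $\PSI:\Gamma\to\R_{\geq0}^\Sigma$, we call $\gamma\in K$ a \emph{$\PSI$-good approximation} to $\x$ if $\x-\gamma\in\Ball(\PSI(\gamma))$. Let $\App$ be the set of $\x\in D_K$ having infinitely many of them. Let $Z(\x,R)$ be the number of them with $\Nm(\dnm\gamma)\leq R$; its mean over $D_K$ is
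\[
V(R)=\sum_{\substack{\gamma\in\Gamma\\ \Nm(\dnm\gamma)\leq R}}\lambda(\Ball(\PSI(\gamma))).
\]

\begin{theorem}\label{thm:main}
Let $K$ be a number field, let $k\in\N$, and let $\PSI$ be any $k$-invariant function. If $V(R)$ is bounded, then $\lambda(\App)=0$. Otherwise $\lambda(\App)=1$, and for almost every $\x$ we have
\begin{equation}\label{eq:asymptotic}
Z(\x,R)=V(R)+O_{\x,\PSI,\eps}\big(V(R)^{\vartheta_k+\eps}\big)\qquad(R\to\infty),
\end{equation}
where $\vartheta_1=\frac12$, $\vartheta_2=\frac34$, and $\vartheta_k=\frac9{10}$ for $k\geq3$.

If the Hecke $L$-functions of $K$ satisfy the Lindel\"of hypothesis, then we may take $\vartheta_k=\frac34$ for all $k\geq2$.
\end{theorem}

Taking $\PSI$ to be supported on one class for each denominator gives the following. Its case $k=1$ is Theorem \ref{thm:palmer} without the conditions \eqref{eq:extra}.

\begin{corollary}
For each ideal $\fn$, choose a vector $\PSI(\fn)\in\R_{\geq0}^\Sigma$ and a $k$-th power class in $\Gamma_\fn$. Then almost every $\x$ lies in $\gamma+\Ball(\PSI(\dnm\gamma))$ for infinitely many $\gamma$ from the chosen classes if and only if $\sum_\fn\Phi_k(\fn)\Psi(\fn)=\infty$.
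\end{corollary}

The next result marks the limits of Theorem \ref{thm:main}. In particular, a square-root error term is special to $k=1$.

\begin{theorem}\label{thm:sharp} Let $K$ be any number field.
\begin{enumerate}
\item[(i)] For each $k\geq2$ there is a $k$-invariant $\PSI$ with $V(R)\to\infty$ such that, for almost every $\x$ and every $\eps>0$, we have $|Z(\x,R)-V(R)|>V(R)^{3/4-\eps}$ for arbitrarily large $R$. For $k=2$ we can also require that $\lambda(\Ball(\PSI(\gamma)))\leq\Nm(\dnm\gamma)^{-1}$ for all $\gamma$.
\item[(ii)] Let $k(R)\to\infty$ as $R\to\infty$. There is a function $\PSI$ with $V(R)\to\infty$ and $\lambda(\App)=0$ whose restriction to each $\Gamma_\fn$ is either zero or $k$-invariant for some $k\leq k(\Nm\fn)$.
\end{enumerate}
\end{theorem}

\textbf{Note.} For $k\geq3$ we have not determined the best exponent unconditionally; it lies between $\frac34$ and $\frac9{10}$. What is missing is the fourth moment bound \eqref{eq:fourth} for characters of order greater than $2$.

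\section{A structure lemma}\label{sec:structure}

Fix $\frac12<\nu\leq\vartheta<1$, and put
\[
\Upsilon(x,y)=(xy)^\nu(x+y)^{2(\vartheta-\nu)},\qquad \Lambda_\kappa(\fn)=\prod_{\fp\mid\fn}(1+p^{-\kappa}).
\]
Let $\cB$ be a complex bilinear form on the $k$-invariant functions supported on $\mathfrak{N}^{-1}/\OK_K$, for some ideal $\mathfrak N$. Writing $\|f\|_1=\sum_\gamma|f(\gamma)|$, we define
\[
\|\cB\|=\sup\frac{|\cB(f,g)|}{\Upsilon(\|f\|_1,\|g\|_1)},
\]
where $f,g$ are non-zero and $|f|,|g|\leq1$. Let $f_\fq$ be the restriction of $f$ to $\Gamma_\fq$. For a function $H$ of two ideals, let $H\cB$ be the form $\sum_{\fq,\fr}H(\fq,\fr)\cB(f_\fq,g_\fr)$.

\begin{lemma}\label{lem:structure}
Let $0<\beta<\frac12$ and $\kappa=\beta(2\nu-1)$. There are ideals $\fa,\fb$, and a set $\mathcal P$ of primes not dividing $\fc=[\fa,\fb]/(\fa,\fb)$, such that
\[
\|\cB\|\ll\Nm(\fc)^{2\beta}\|H\cB\|,
\]
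with a constant independent of $\cB$ and $\mathfrak N$. Here $H(\fq,\fr)=\Lambda_\kappa(\fm\fe\fm'\fe')$ if
\begin{equation}\label{eq:shape}
\fq=\fa\fm/\fe,\qquad\fr=\fb\fm'/\fe'
\end{equation}
with $\fm,\fe,\fm',\fe'$ pairwise coprime and composed of primes in $\mathcal P$, and $H(\fq,\fr)=0$ otherwise.
\end{lemma}

\textbf{Remark.} The concentration argument below is that of Green and Walker (\cite{GW}) and of \cite{HVW}, and goes back to \cite{KM}. In those papers the unwanted pairs are discarded using positivity. Our forms oscillate, so we compensate for the discarded pairs with the weight $\Lambda_\kappa$.

\begin{proof}
We may assume that $\cB\neq0$. Fix $\fp\mid\mathfrak N$, and let $\cB_{ij}$ be the part of $\cB$ with $v_\fp(\fq)=i$ and $v_\fp(\fr)=j$. Put $A_{ii}=1$, and $A_{ij}=Ap^{\beta|i-j|}$ for $i\neq j$, where $A$ is large in terms of $\beta$ and $\nu$. We claim that either $\|\cB\|\leq A_{ij}\|\cB_{ij}\|$ for some $i,j$, or
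\begin{equation}\label{eq:cross}
\|\cB\|\leq\Big\|\cB_{ll}+(1+p^{-\kappa})\sum_{j\neq l}(\cB_{lj}+\cB_{jl})\Big\|\quad\text{for some }l.
\end{equation}

Suppose the first alternative fails. As $\Upsilon(x,y)\geq(xy)^\vartheta$ and $\vartheta<1$, compactness shows that the supremum defining $\|\cB\|$ is attained, say at $f,g$. Let $x_i$ and $y_i$ be the proportions of $\|f\|_1$ and $\|g\|_1$ coming from denominators of valuation $i$, and put $m_{ij}=\cB_{ij}(f,g)/\cB(f,g)$. Then
\[
\sum_{i,j}m_{ij}=1,\qquad|m_{ij}|\leq(x_iy_j)^\nu/A_{ij}.
\]
By Cauchy--Schwarz on each diagonal, the terms with $i\neq j$ contribute $O(p^{-\beta}/A)$. Choose $l$ to maximise $x_ly_l=1-\xi$. The terms with $i=j$ contribute at most $(1-\xi)^{\nu-1/2}$, so $\xi\ll p^{-\beta}/A$. Hence $4\xi^{2\nu-1}\leq p^{-\kappa}$ if $A$ is large.

Write $1=m_{ll}+c+b$, where $b$ is the sum of the $m_{ij}$ with $i\neq l$ and $j\neq l$. Applying the definition of $\|\cB\|$ to the corresponding parts of $f$ and $g$ gives $|b|\leq\xi^{2\nu}\leq p^{-\kappa}\xi/4$. Since $|m_{ll}|\leq1-\xi/2$, we get $\re c\geq\xi/4$. Therefore
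\[
\re\big(m_{ll}+(1+p^{-\kappa})c\big)=\re(1-b+p^{-\kappa}c)\geq1,
\]
which proves \eqref{eq:cross}.

Now apply the claim at each prime of $\mathfrak N$ in turn, always to the form produced by the previous step. In the first alternative, give $\fa,\fb$ the valuations $i,j$. In the second, give both the valuation $l$ and put $\fp$ in $\mathcal P$. The final form is $H\cB$, and the total loss is $\Nm(\fc)^\beta\prod_{\fp\mid\fc}A\ll\Nm(\fc)^{2\beta}$.
\end{proof}

\section{Character sums}\label{sec:characters}

Let $\cX$ be the group of continuous characters $\chi=\prod\chi_\fp$ of $\cU$ with $\chi^k=1$. The conductor $\ff_\chi$ is squarefree away from $k$ and has bounded exponents at the primes dividing $k$, and $O(\Nm\ff^\eps)$ characters have conductor $\ff$. Fix a uniformiser at each prime, and extend $\chi_\fp$ to $K_\fp^\times$ by giving it the value $1$ there. This defines $\chi(\theta)=\prod_\fp\chi_\fp(\theta)$ for $\theta\in K^\times$.

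We write $\widehat W(h)=\int W(z)e(-\Tr hz)\,d\lambda(z)$. Fix a smooth compactly supported $W$ on $K_\infty$, depending only on the $|z_\rho|$, with $\widehat W\geq0$ everywhere and $\widehat W\geq1$ on $\Ball(1,\ldots,1)$. For a fractional ideal $\ft$ and $r\in\R_{>0}^\Sigma$, put
\[
T(\chi,\ft,r)=\sum_{\substack{0\neq\theta\in\ft^{-1}\\(\theta\ft,\ff_\chi)=1}}\chi(\theta)W(\theta/r)-1_{\chi=1}\,|r|\Nm(\ft)\widehat W(0).
\]
Non-zero elements of $\ft^{-1}$ have norm at least $1/\Nm\ft$ in absolute value, so
\begin{equation}\label{eq:count}
\#\{0\neq\theta\in\ft^{-1}\cap\Ball(r)\}\ll|r|\Nm\ft,\qquad T(\chi,\ft,r)\ll|r|\Nm\ft.
\end{equation}
For $Y\geq1$, let $T_Y(\chi)$ be the supremum of $|T(\chi,\ft,r)|$ subject to $Y\leq|r|\Nm\ft\leq2Y$. Our first aim is the following.

\begin{lemma}\label{lem:moment}
Let $s>1/(1-\vartheta_k)$. There is $\delta>0$ such that, for all $F,Y\geq1$,
\[
\sum_{\Nm\ff_\chi\leq F}\big(T_Y(\chi)/Y\big)^s\ll F^{1+\eps}Y^{-2-\delta}.
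\]
\end{lemma}

The proof needs three preliminary lemmas. Ray class characters may be ramified at the real places, and are taken to vanish on ideals not prime to their modulus.

\begin{lemma}\label{lem:ray}
Let $S$ be a sufficiently large finite set of primes, and write $[\theta]$ for the part of $\theta\OK_K$ prime to $S$. There is an ideal $\fs$ whose prime factors are those in $S$, with the following property. For each $\chi\in\cX$ there are a ray class character $\omega_\chi$ modulo $\fs\ff_\chi$, of order dividing $k$, and a character $\iota_\chi$ of the finite group $\prod_{v\in S\cup\Sigma}K_v^\times/K_v^{\times k}$, such that
\[
\chi(\theta)=\iota_\chi(\theta)\,\omega_\chi([\theta])\quad\text{whenever $[\theta]$ is prime to $\ff_\chi$.}
\]
\end{lemma}

\begin{proof}
Let $C_K$ be the idele class group. If $u\in\cU$ equals $\alpha z^k$, with $\alpha\in K^\times$ and $z$ an idele, then $\alpha\OK_K$ is a $k$-th power. Such $\alpha$ lie in finitely many classes modulo $K^{\times k}$, and the class determines $u$ modulo $\cU^k$. So $\cU/\cU^k\to C_K/C_K^k$ has finite kernel, and the characters which extend to $C_K/C_K^k$ have finite index in $\cX$. Let $S$ contain the primes dividing the conductors of a set of coset representatives. Then every $\chi$ agrees, on $\OK_\fp^\times$ for all $\fp\notin S$, with a character of $C_K/C_K^k$. The lemma expresses the triviality of this character at $\theta$.
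\end{proof}

We fix integral ideals representing the ideal classes, and take $S$ to contain their prime factors and those of $2k$.

Mellin inversion on the line of real part $\eps$, together with the convexity bound, shows that a non-principal ray class character $\omega$ whose modulus has norm $Q$ satisfies
\begin{equation}\label{eq:convexity}
\sum_\fn\omega(\fn)e^{-\Nm\fn/x}\ll x^\eps Q^{1/2+\eps}\qquad(x\geq1).
\end{equation}

\begin{lemma}\label{lem:sieve}
Let $\omega_1,\ldots,\omega_R$ be ray class characters of a fixed number field, with moduli of norm at most $Q$, induced by distinct primitive characters. If $|b(\fn)|\leq1$, $Y\geq1$ and $t\in\N$, then
\[
\sum_{i\leq R}\Big|\frac1Y\sum_{\Nm\fn\leq Y}b(\fn)\omega_i(\fn)\Big|^{2t}\ll Q^\eps(1+RQY^{-t}).
\]
\end{lemma}

\begin{proof}
Duality and \eqref{eq:convexity} give
\[
\sum_i\Big|\sum_{\Nm\fn\leq x}c(\fn)\omega_i(\fn)\Big|^2\ll\big(x+RQ(xQ)^\eps\big)\sum_\fn|c(\fn)|^2.
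\]
If $Y<Q^4$, apply this to the $t$-th power of the inner sum and use the divisor bound. If $Y\geq Q^4$, then since $R\ll Q^2$ it gives the bound $O(1)$ for $t=1$, and hence for all $t$.
\end{proof}

\begin{lemma}\label{lem:linear}
For any finite $\mathcal Y\subset\cX\setminus\{1\}$ and $t\geq1$, we have
\[
\sum_{\chi\in\mathcal Y}T_Y(\chi)^t\ll\sup_{\ft,b}\sum_{\chi\in\mathcal Y}\Big|\sum_{\substack{0\neq\theta\in\ft^{-1}\\(\theta\ft,\ff_\chi)=1}}b(\theta)\chi(\theta)\Big|^t.
\]
Here $\ft$ runs over the class representatives, and $b$ over functions with $|b|\leq1$ supported where $|\rho(\theta)|\ll Y^{1/n}$ for all $\rho$.
\end{lemma}

\begin{proof}
Rescaling $\theta$ by an element of $K^\times$ does not change $|T|$. By the unit theorem we may therefore assume that $\ft$ is a class representative and that all $r_\rho\asymp Y^{1/n}$. The functions $z\mapsto W(Y^{1/n}z/r)$ then have Fourier transforms bounded by a single integrable function. Apply Fourier inversion and H\"older's inequality.
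\end{proof}

In Lemma \ref{lem:linear}, the ideal $[\theta]$ is integral of norm $O(Y)$, and each value of it arises $O(Y^\eps)$ times. Split $\mathcal Y$ into $O(1)$ parts according to $\iota_\chi$ and the primes of $S$ dividing $\ff_\chi$. On each part, the $\omega_\chi$ come from distinct primitive characters, and the inner sum takes the form
\begin{equation}\label{eq:idealsum}
\sum_{\Nm\fn\ll Y}b'(\fn)\omega_\chi(\fn),\qquad b'(\fn)\ll Y^\eps,
\end{equation}
with $b'$ independent of $\chi$.

\begin{proof}[Proof of Lemma \ref{lem:moment}]
Poisson summation gives $T_Y(1)\ll1$. This settles the case $k=1$, and allows us to assume that $\chi\neq1$. Poisson summation and the evaluation of Gauss sums then give
\begin{equation}\label{eq:dual}
|T(\chi,\ft,r)|\asymp\frac{|r|\Nm\ft}{(\Nm\ff_\chi)^{1/2}}\,|T'(\overline\chi,\ff_\chi\fD/\ft,1/r)|,
\end{equation}
where $T'$ is defined with $\widehat W$ in place of $W$. As \eqref{eq:count} also holds for $T'$, we obtain
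\begin{equation}\label{eq:PV}
T_Y(\chi)\ll F^{1/2}.
\end{equation}

Next, $T(\chi,\ft,r)=\sum_{\theta\in K^\times}\phi(\theta y)$ for an idele $y$ of norm $(|r|\Nm\ft)^{-1}$. Here $\phi$ has the component $W$ at infinity, $\chi_\fp1_{\OK_\fp^\times}$ at $\fp\mid\ff_\chi$, and $1_{\OK_\fp}$ elsewhere. Mellin inversion on $C_K$ writes this as a constant multiple of the integral of
\[
\overline\omega(y)(|r|\Nm\ft)^{1/2}L(\tfrac12,\omega)\int_{K_\infty^\times}W(z)\omega_\infty(z)|\Nm z|^{1/2}\,d^\times z
\]
over the unitary Hecke characters $\omega$ restricting to $\overline\chi$ on $\cU$. There is no pole to cross, as $\chi\neq1$. These $\omega$ form a coset of the group of characters unramified at all primes, and the last factor decays faster than any power of the analytic conductor of $\omega_\infty$. Michel and Venkatesh (Theorem 1.1 in \cite{MV}) prove that $L(\frac12,\omega)\ll C(\omega)^{1/4-\delta_0}$ for an absolute $\delta_0\in(0,\frac14)$, where $C(\omega)$ is the analytic conductor. Hence
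\begin{equation}\label{eq:subconvex}
T_Y(\chi)\ll Y^{1/2}F^{1/4-\delta_0}.
\end{equation}
The Lindel\"of hypothesis $L(\frac12,\omega)\ll C(\omega)^\eps$ would give $T_Y(\chi)\ll Y^{1/2}F^\eps$, and so the lemma for all $s>4$.

By \eqref{eq:idealsum} and Lemma \ref{lem:sieve}, we have
\begin{equation}\label{eq:highmoment}
\sum_\chi(T_Y(\chi)/Y)^{2t}\ll(FY)^\eps\qquad\text{if }Y^t\geq F^2.
\end{equation}
Let $s>10$; we shall take $\delta\leq1$. The lemma is trivial if $Y\leq2$ or $F^\eps\geq Y^3$, so we may write $F=Y^u$ with $u\ll_\eps1$. If $u\leq2$, then \eqref{eq:PV} and the case $t=4$ of \eqref{eq:highmoment} bound the tenth moment of $T_Y/Y$ by $(FY)^\eps FY^{-2}$. If $u>2$, then H\"older's inequality and the case $t=\lceil2u\rceil$ bound it by
\[
(FY)^\eps F^{1-5/t}\leq(FY)^\eps FY^{-5u/(2u+1)}.
\]
This suffices when $u\geq2+4\delta_0$. For smaller $u$, \eqref{eq:subconvex} gives $T_Y(\chi)/Y\ll Y^{-\delta_0}$, which we apply to the remaining $s-10$ powers. The lemma follows for all $k$ when $s>10$.

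Finally, let $k=2$. The quadratic large sieve of Goldmakher and Louvel (Theorem 1.1 in \cite{GL}, in dual form) gives
\[
\sum_{\Nm\ff_\chi\leq F}\Big|\sum_{\Nm\fn\leq x}c(\fn)\omega_\chi(\fn)\Big|^2\ll(Fx)^\eps(F+x)\sum_\fn|c(\fn)|^2
\]
for $c$ supported on squarefree ideals. (For $S$ large, each $\omega_\chi$ is a member of the Hecke family of \S2 of \cite{GL} times one of finitely many characters.) Removing square factors by the triangle inequality, we get the bound $(Fx)^\eps(F+x)x$ for arbitrary $|c|\leq1$. Applied to the square of \eqref{eq:idealsum}, this gives
\begin{equation}\label{eq:fourth}
\sum_{\Nm\ff_\chi\leq F}T_Y(\chi)^4\ll(FY)^\eps FY^2
\end{equation}
when $Y^2\ll F$. When $Y^2>F$, consider the $\chi$ with $\Nm\ff_\chi\asymp F_1\leq F$. If $F_1\ll Y$, use \eqref{eq:PV}. Otherwise use \eqref{eq:dual}, and apply the case just proved to $T'$, whose length is $\asymp F_1/Y\leq F_1^{1/2}$; the rapid decay of $\widehat W$ lets us truncate it at the cost of a factor $F^\eps$. So \eqref{eq:fourth} always holds. H\"older's inequality between the exponents $4$ and $11$ now gives the lemma for every $s>4$.
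\end{proof}

The factor $F^\eps$ makes Lemma \ref{lem:moment} useless for very large conductors. For these we use reciprocity.

Regard $K$ as a subfield of $\C$. A \emph{type} is an element $\tau$ of $\frac1k\Z/\Z$. If $\tau=c/d$ in lowest terms, let $L_\tau=K(e(1/d))$, and let $(\frac{\cdot}{\cdot})_\tau$ be the $c$-th power of the $d$-th power residue symbol of $L_\tau$. We call $\tau$ \emph{rational} if $L_\tau=K$. Two types are \emph{matched} if they are rational and their sum is $0$.

An ideal $\fM$ of $L_\tau$ is \emph{simple} if $\fm=\Nm_{L_\tau/K}\fM$ is squarefree and prime to $S$. Its residue ring is then $\OK_K/\fm$, so $(\frac{\cdot}{\fM})_\tau$ defines a character $\chi_{\tau,\fM}\in\cX$. For $\fp\notin S$, every local component $\chi_\fp$ is of the form $\chi_{\tau,\mathfrak P}$ with $\mathfrak P$ above $\fp$, because if it has order $d$ then $\fp$ splits completely in $K(e(1/d))$. For rational $\tau$ and any ideal $\fm$ of $K$, we let $\chi_{\tau,\fm}$ be the character attached to the product of the primes of $\fm$ outside $S$.

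\begin{lemma}\label{lem:theta}
Let $\tau\neq0$ be rational, let $t\in\N$, and let $M\geq Y^{3t}$. Uniformly in $\xi\in\cX$, we have
\[
\sum_{\substack{\fm\ \mathrm{simple},\ \Nm\fm\leq M\\(\fm,\ff_\xi)=1}}T_Y(\xi\chi_{\tau,\fm})^{2t}\ll MY^{t+\eps}.
\]
\end{lemma}

\begin{proof}
The trivial character contributes $O(1)$. By Lemma \ref{lem:linear} and positivity, it is enough to bound
\[
\sum_{(\fm,\fs)=1}e^{-\Nm\fm/M}\Big|\sum_\theta b(\theta)\Big(\frac\theta\fm\Big)_\tau\Big|^{2t}.
\]
On expanding, each tuple $\theta_1,\ldots,\theta_{2t}$ gives a ray class character in $\fm$, with a modulus of norm $O(Y^{2t})$. It is ramified at any prime which divides $[\theta_1\cdots\theta_{2t}]$ exactly once. By \eqref{eq:convexity}, the tuples having such a prime contribute $O(Y^{3t}(MY)^\eps)$. There are $O(Y^{t+\eps})$ other tuples, and each contributes $O(M)$.
\end{proof}

The last lemma of this section is a bilinear estimate of the kind introduced by Heilbronn (\cite{Heilbronn}). Matched types are analogous to the unlinked indices in the work of Fouvry and Kl\"uners (\cite{FK}): for them, reciprocity destroys the oscillation.

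\begin{lemma}\label{lem:bilinear}
Suppose that $\tau,\tau'$ are not matched. Let $\fM,\fM'$ run over simple ideals of $L_\tau,L_{\tau'}$ with $\Nm\fM\leq Y$ and $\Nm\fM'\leq Y'$, whose relative norms $\fm,\fm'$ are coprime. Let $\beta_\fM,\beta'_{\fM'}\in K^\times$ satisfy $[\beta_\fM]=\fm$ and $[\beta'_{\fM'}]=\fm'$. If $|a|,|b|\leq1$, then
\[
\sum_{\fM,\fM'}a(\fM)b(\fM')\chi_{\tau,\fM}(\beta'_{\fM'})\chi_{\tau',\fM'}(\beta_\fM)\ll YY'\min(Y,Y')^{-1/(2k+3)}.
\]
\end{lemma}

\begin{proof}
By symmetry we may take $Y\leq Y'$. Write $L=L_{\tau'}$ and $\chi=\chi_{\tau,\fM}$. After splitting the sum according to $\iota_\chi$ and modifying $b$, we may replace the kernel by
\[
\Omega_\fM(\fM')=\omega_\chi(\Nm_{L/K}\fM')\Big(\frac{\beta_\fM}{\fM'}\Big)_{\tau'}.
\]
This is a ray class character of $L$ modulo $\fm$ times a fixed power of $\fs$, and it vanishes unless $(\fm,\fm')=1$.

We claim that for each $\fp\mid\fm$ it is ramified at some prime above $\fp$. Suppose not. Let $u\in\OK_L$ be totally positive, prime to $\fp$, and congruent to $1$ modulo $\fm/\fp$ and modulo a high power of $\fs$. By Lemma \ref{lem:ray} and the product formula for Hilbert symbols (Chapter VI, \S8 of \cite{Neukirch}),
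\[
1=\Omega_\fM(u\OK_L)=\chi_\fp(\Nm_{L/K}u)\Big(\frac{u}{\fp\OK_L}\Big)_{\tau'}.
\]
Replacing $u$ by a conjugate over $K$ fixes the first factor and conjugates the second. So all values of the second factor lie in $K$. These values generate $L$, whence $L=K$. The identity now reads $\chi_\fp=\chi_{-\tau',\fp}$. Comparing orders shows that $\tau$ is rational, and then that $\tau=-\tau'$, contrary to our hypothesis.

Thus the primitive character inducing $\Omega_\fM$ determines $\fm$, and arises from $O(Y^\eps)$ ideals $\fM$. Lemma \ref{lem:sieve}, with $R\ll Y$, $Q\ll Y^k$ and $t=k+1$, gives
\[
\sum_\fM\Big|\sum_{\fM'}b(\fM')\Omega_\fM(\fM')\Big|^{2k+2}\ll Y^\eps(Y')^{2k+2},
\]
and H\"older's inequality finishes the proof.
\end{proof}

\section{Overlap estimates}\label{sec:overlap}

Fix $s>1/(1-\vartheta_k)$, and put $\vartheta=1-1/s$. Let $r\in\R_{>0}^\Sigma$ and $\Delta=|r|$. For finitely supported $f,g$ on $\Gamma$, we define
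\[
\cC(f,g)=\sum_{\theta\in K^\times}W(\theta/r)(f*g)(\theta)-\Delta\widehat W(0)\sum_\Gamma f\sum_\Gamma g,
\]
where $(f*g)(\theta)=\sum_{\gamma\in\Gamma}f(\gamma)g(\theta-\gamma)$. Up to a change of sign in $g$, this counts close pairs of distinct points and subtracts their expected number. This section is devoted to the following bound.

\begin{theorem}\label{thm:overlap}
If $f,g$ are $k$-invariant and $|f|,|g|\leq1$, then
\[
\cC(f,g)\ll\Delta^{2\vartheta-1}(\|f\|_1+\|g\|_1)^{2\vartheta}.
\]
\end{theorem}

\subsection{Two denominators}
If $\ff_\chi\mid\fq$, then $\chi(\gamma)$ is well defined for $\gamma\in\Gamma_\fq$, using any non-zero lift to $K$. Denote this function on $\Gamma_\fq$ by $e_{\fq,\chi}$. These functions form an orthonormal basis of the $k$-invariant functions on $\Gamma_\fq$, for the uniform probability measure.

Given $\fq$ and $\fr$, put $\fl=[\fq,\fr]$ and $\fh=\fl/(\fq,\fr)$. The convolution of $e_{\fq,\chi}$ and $e_{\fr,\chi'}$ is supported on $\fl^{-1}$, factors over the primes, and transforms under $\cU$ by $\chi\chi'$. So for $0\neq\theta\in\fl^{-1}$ we can write
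\begin{equation}\label{eq:convolution}
(e_{\fq,\chi}*e_{\fr,\chi'})(\theta)=\frac{\Phi(\fq)\Phi(\fr)}{\Nm\fl}\,\chi\chi'(\theta)\prod_{\fp\mid\fl}J_\fp(v_\fp(\theta\fl)),
\end{equation}
where trivially $|J_\fp|\leq p/(p-1)$. For trivial characters this is the computation of Pollington and Vaughan (\cite{PV}). If $\fp\nmid k$, direct calculation gives
\begin{equation}\label{eq:J}
J_\fp(i)=\begin{cases}
\dfrac p{p-1}\,1_{i=0}\,1_{\chi'_\fp=1}&\text{if }v_\fp(\fq)>v_\fp(\fr),\\[2ex]
\dfrac p{(p-1)^2}\displaystyle\sum_{u\not\equiv0,1\bmod\fp}\chi_\fp(u)\chi'_\fp(1-u)&\text{if }v_\fp(\fq)=v_\fp(\fr),\ i=0,\\[3ex]
\dfrac p{p-1}\,\chi_\fp(-1)\,1_{\chi_\fp\chi'_\fp=1}&\text{if }v_\fp(\fq)=v_\fp(\fr),\ i\geq1,
\end{cases}
\end{equation}
and symmetrically if $v_\fp(\fq)<v_\fp(\fr)$. The Jacobi sum is $p-2$ if both characters are trivial, is $-1$ if just one is, and otherwise has modulus at most $\sqrt p$.

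If $\fp\mid k$, choose $i_0$ with $1+\fp^{i_0}\OK_\fp\subset\OK_\fp^{\times k}$. The local convolution is invariant under translation by $\fp^{i_0}\fl^{-1}$. So $J_\fp(i)$ is constant for $i\geq i_0$, and the constant is zero unless $\chi_\fp\chi'_\fp=1$.

Let $w(\chi)$ be the product of the norms of the primes dividing $\ff_\chi$ but not $\fh$. For $P\geq1$, a \emph{$P$-cluster} is a set of the form $\{\chi_0\xi:\Nm\ff_\xi\leq2P\}\subset\cX$.

\begin{lemma}\label{lem:pair}
Let $0<\sigma\leq1$ and $0<\eta_0<\min(\sigma,\frac12-\frac1s)$. Suppose that
\[
|T(\chi,\fl/\fd,r)|\leq T^*(\chi)(\Delta\Nm\fl/\Nm\fd)^\sigma
\]
for all $\chi$ and all ideals $\fd$. Let $f=\sum a_\chi e_{\fq,\chi}$ and $g=\sum b_\chi e_{\fr,\chi}$, where each of $a$ and $b$ is supported on a union of at most $k$ $P$-clusters. Then
\begin{multline*}
\frac{|\cC(f,g)|}{\Delta\Phi(\fq)\Phi(\fr)}\ll(\Delta\Nm\fl)^{\sigma-1}P^{2\eps}\Lambda_\eps(\fh)\\
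\times\Big(\sum_\chi\frac{|a_\chi|^2}{w(\chi)^{\eta_0}}\Big)^{1/2}\Big(\sum_\chi\frac{|b_\chi|^2}{w(\chi)^{\eta_0}}\Big)^{1/2}\max_{a_\chi b_{\chi'}\neq0}\frac{T^*(\chi\chi')}{w(\chi\chi')^{1/s}}.
\end{multline*}
\end{lemma}

\begin{proof}
We may assume there is one cluster on each side, with centres $\chi_0$ and $\chi_0'$. Put $c_\fp(i)=J_\fp(i)$ if $\chi_\fp\chi'_\fp\neq1$, and $c_\fp(i)=J_\fp(i)-J_\fp(i-1)$ otherwise, where $J_\fp(-1)=0$. Then \eqref{eq:convolution} gives
\[
\cC(e_{\fq,\chi},e_{\fr,\chi'})=\frac{\Phi(\fq)\Phi(\fr)}{\Nm\fl}\sum_{\fd}T(\chi\chi',\fl/\fd,r)\prod_{\fp\mid\fl}c_\fp(v_\fp(\fd)),
\]
where $\fd$ is composed of primes dividing $\fl$. (The subtracted terms agree, as one sees by averaging \eqref{eq:convolution} over a large box.) Taking absolute values leads to the tensor product of the matrices
\[
\Big(\sum_i|c_\fp(i)|p^{-i\sigma}\Big)_{\chi_\fp,\chi'_\fp},
\]
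which have bounded size. We insert weights into these and bound their operator norms. Primes of bounded norm cost $O(1)$, so let $p$ be large.

Suppose $\fp\nmid\fh$. Multiply each entry by $p^{\eta_0/2}$ for each non-trivial index, and by $p^{1/s}$ if $\chi_\fp\chi'_\fp\neq1$; this accounts for the powers of $w$ in the statement. By \eqref{eq:J}, the entry with both indices trivial is $1+O(p^{-1-\sigma})$. The other entries in its row and column are $O(p^{-1+1/s+\eta_0/2})$. The remaining block has entries $O(p^{-1/2+1/s+\eta_0}+p^{-\sigma+\eta_0})$, and so has norm at most $\frac12$. The whole matrix therefore has norm
\[
1+O(p^{-1-\sigma}+p^{-2+2/s+\eta_0}),
\]
and the product of these norms is bounded.

Suppose $\fp\mid\fh$, say $v_\fp(\fq)>v_\fp(\fr)$. There is one non-zero column, with entries $1+O(p^{-\sigma})$. Multiply those with $\chi_\fp\neq\chi_{0,\fp}$ by $p^{-\eps}$. The norm is then at most $1+p^{-\eps}$, and the total cost of these weights on both sides is $O(P^{2\eps})$.
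\end{proof}

\subsection{Structured denominators}
Choose a smooth $\upsilon\geq0$ supported in $[\frac12,2]$, with $\sum_X\upsilon(y/X)=1$ for $y\geq1$, where $X\geq1$ is dyadic. Let $\cC_X$ be the form $\cC$ weighted by $\upsilon(\Nm\fl/X)$.

Let $\fa,\fb,\fc,H$ be as in Lemma \ref{lem:structure}, for any fixed $\kappa\in(0,\frac12)$. Let $f,g$ be as in Theorem \ref{thm:overlap}, and supported on denominators \eqref{eq:shape} with
\[
M\leq\Nm\fm<2M,\qquad M'\leq\Nm\fm'<2M'.
\]
When $H(\fq,\fr)\neq0$ we have $\fl=[\fa,\fb]\fm\fm'$ and $\fh=\fc\fm\fe\fm'\fe'$. So $H\cC_X(f,g)$ vanishes unless $\Nm([\fa,\fb])MM'\asymp X$, which we now assume. Put
\[
C=\Nm\fc,\quad D=\max(1,\Delta X),\quad I=\max(M/M',M'/M),\quad E=CDI,
\]
and let
\[
G=\Nm(\fa\fb)(MM')^2\asymp X^2/C,\qquad\varrho=\|f\|_1\|g\|_1/G.
\]

We give $\fq$ the mass
\begin{equation}\label{eq:mass}
\frac{\Phi(\fq)}{M^2\Nm\fa}\leq\frac2M\cdot\frac{\Phi(\fa/\fe)}{\Nm\fa},
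\end{equation}
and similarly for $\fr$. Let $\E$ denote the sum against the product of these masses, over pairs with $H(\fq,\fr)\neq0$. Then
\[
H\cC_X(f,g)=\Delta G\cZ,\qquad\cZ=\E\,H(\fq,\fr)\,\upsilon\Big(\frac{\Nm\fl}X\Big)\frac{\cC(f_\fq,g_\fr)}{\Delta\Phi(\fq)\Phi(\fr)}.
\]
The last factor in \eqref{eq:mass} is the probability that a random residue modulo $\fa$ has greatest common divisor $\fe$ with $\fa$. So $\E$ is at most a constant times an expectation under which $\fm,\fe,\fm',\fe'$ are independent, and each is divisible by any given $\fd$ with probability $O(1/\Nm\fd)$. In particular $\varrho\ll1$. Expanding in divisor sums, we also get
\begin{equation}\label{eq:averages}
\E\,\Lambda_a(\fm\fe\fm'\fe')^t\ll1,\qquad\E\,\Nm\big((\ff,\fm\fe\fm'\fe')\big)\ll\Nm\ff^\eps
\end{equation}
for any fixed $a,t>0$ and any ideal $\ff$.

Write $f_\fq=\sum a_{\fq,\chi}e_{\fq,\chi}$ and $g_\fr=\sum b_{\fr,\chi'}e_{\fr,\chi'}$. We define the \emph{level} of $(\fq,\chi)$ to be the least norm of the conductor of $\chi\overline{\chi_{\tau,\fm}}$, as $\tau$ runs over the rational types. The level of $(\fr,\chi')$ is defined in the same way using $\fm'$. For dyadic $P_1,P_2\geq1$, let $\cZ(P_1,P_2)$ be the part of $\cZ$ in which the two levels lie in $[P_1,2P_1)$ and $[P_2,2P_2)$, and put $P=\max(P_1,P_2)$.

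\begin{lemma}\label{lem:three}
There are $A,c>0$, depending only on $K$, $k$ and $s$, such that with $\delta$ a sufficiently small positive constant we have
\begin{align}
\cZ(P_1,P_2)&\ll(PE)^\eps\varrho^{1-\eps},\label{eq:first}\\
\cZ(P_1,P_2)&\ll(PE)^\eps\varrho^{\vartheta-\eps}C^{1/s}D^{-(2+\delta)/s},\label{eq:second}\\
\cZ(P_1,P_2)&\ll E^AP^{-c}.\label{eq:third}
\end{align}
\end{lemma}

\begin{proof}[Proof of \eqref{eq:first} and \eqref{eq:second}]
Let $\varrho_\fq$ and $\varrho'_\fr$ be the means of $|f|$ on $\Gamma_\fq$ and of $|g|$ on $\Gamma_\fr$, so that $\E\,\varrho_\fq\varrho'_\fr\leq\varrho$. The classes in $\Gamma_\fq$ form a product of sets of bounded size, one for each $\fp\mid\fq$. On such a product, the hypercontractive inequality (Chapter 10 of \cite{ODonnell}) states that $\|\phi\|_t\leq A_t^j\|\phi\|_2$ for $t>2$, whenever $\phi$ is a sum of functions of at most $j$ coordinates each. A character with $\Nm\ff_\xi\leq2P$ depends on $o(\log P)$ coordinates as $P\to\infty$. By duality, with $t$ large, it follows that
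\begin{equation}\label{eq:hyper}
\Big(\sum_{\chi\text{ in a $P$-cluster}}|a_{\fq,\chi}|^2\Big)^{1/2}\ll P^\eps\varrho_\fq^{1-\eps},
\end{equation}
and likewise for $g$. By \eqref{eq:count}, we may apply Lemma \ref{lem:pair} with $\sigma=1$ and $T^*\ll1$. Then \eqref{eq:hyper}, \eqref{eq:averages} and H\"older's inequality give \eqref{eq:first}.

For \eqref{eq:second}, take $\delta$ from Lemma \ref{lem:moment}, decreased if necessary so that $\sigma=1-(2+\delta)/s$ is positive, and at least $\frac12$ if $k\geq2$. We apply Lemma \ref{lem:pair} with $T^*(\chi)$ a constant multiple of
\[
1+\max_{\substack{1\leq Y\leq2D\\Y\text{ dyadic}}}Y^{-\sigma}T_Y(\chi).
\]
(If $\Delta X<1$, then \eqref{eq:second} already follows from \eqref{eq:first}.) By \eqref{eq:hyper} and H\"older's inequality, it suffices to show that
\begin{equation}\label{eq:goal}
\E\max_{\chi,\chi'}\frac{T^*(\chi\chi')^s}{w(\chi\chi')}\ll C(PE)^\eps.
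\end{equation}
Here $\chi\chi'=\xi\chi_{\tau,\fm}\chi_{\tau',\fm'}$, with $\tau,\tau'$ rational and $\Nm\ff_\xi\leq4P^2$, and $w(\chi\chi')=w(\xi)$.

A character of conductor $\ff$ has $1/w\ll\Nm((\ff,\fh))/\Nm\ff$, and hence $\E(1/w)\ll C\Nm\ff^{-1+\eps}$ by \eqref{eq:averages}. So by Lemma \ref{lem:moment}, the products $\chi\chi'$ whose conductors have norm at most $F$ contribute $O(C(FD)^\eps)$ to \eqref{eq:goal}. This covers the case $\tau=\tau'=0$. Since $MM'=I\min(M,M')^2$, it also covers the case $\min(M,M')\leq(2DP)^{A_1}$, for any fixed $A_1$.

In the remaining case we may suppose that $\tau\neq0$ and $M>(2DP)^{A_1}$, with $A_1$ large. Replace the maximum by a sum over $\xi,\tau,\tau'$. Write $\fm=\fm_0\fm_1$, where $\fm_1$ is the product of the primes which divide $\fm$ exactly once and do not divide $\fs\ff_\xi$. Euler products give
\[
\sum_{\fm_0}\Nm\fm_0^{-2/3}\ll P^\eps,\qquad\sum_{\fm_0}\frac{\Nm((\ff_\xi,\fm_0))}{\Nm\fm_0}\ll P^\eps.
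\]
By the first bound, the terms with $\Nm\fm_0>M^{1/2}$ contribute $O(D^sP^3M^{-1/6})=O(1)$. For the other terms, Lemma \ref{lem:theta} with $2t\geq s$, H\"older's inequality and $\sigma\geq\frac12$ give
\[
\frac1M\sum_{\fm_1}T^*(\xi\chi_{\tau,\fm_0}\chi_{\tau',\fm'}\chi_{\tau,\fm_1})^s\ll\frac{D^\eps}{\Nm\fm_0}.
\]
As $w(\xi)$ does not depend on $\fm_1$, summing over $\fm_0,\fe,\fm',\fe'$ shows that each $\xi$ contributes $O(C(PD)^\eps/\Nm\ff_\xi)$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:third}]
By symmetry, let $P=P_1$. Put $P_0=P^{c_0}$, where $c_0>0$ is small in terms of $K$ and $k$. In view of \eqref{eq:first}, we may assume that $P$ is large and $E\leq P_0^{1/2}$, and we must then save a power of $P$.

\emph{Step 1: removing irregular terms.} By \eqref{eq:J}, we may assume that $\chi_\fp=1$ whenever $\fp\mid\fe$ and $\fp\nmid k$, and likewise for $\chi'$ and $\fe'$. Let $\ff$ be the part of $\ff_\chi$ prime to $\fm$, and $\ff'$ the part of $\ff_{\chi'}$ prime to $\fm'$. Call $(\fq,\chi)$ \emph{regular} if $\Lambda_\kappa(\fm\fe)$, the norm of the squarefull part of $\fm$, and $\Nm\ff$ are all at most $P_0$; similarly for $(\fr,\chi')$.

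By Lemma \ref{lem:pair} with $\sigma=1$, and Cauchy--Schwarz, the irregular $(\fq,\chi)$ contribute
\[
\ll P^\eps\Big(\E\sum_{\chi:\,(\fq,\chi)\text{ irregular}}|a_{\fq,\chi}|^2w(\chi)^{-\eta_0}\Big)^{1/2}.
\]
We have $\sum_\chi|a_{\fq,\chi}|^2\leq1$, and the first two conditions fail on a set of mass $O(P_0^{-1/2})$. If $(\fq,\chi)$ is fixed and $\Nm\ff>P_0$, then
\[
w(\chi)^{-1}\ll C\Nm((\ff,\fm'\fe'))/\Nm\ff,
\]
whose average over $\fr$ is $O(P_0^{-1/3})$. So the irregular terms contribute $O(P^\eps P_0^{-\eta_0/6})$. The same holds on the other side, and we keep only regular terms from now on.

\emph{Step 2: separating the variables.} We will fix several parameters, at a total cost of $P_0^{O(1)}$, where the exponent does not depend on $c_0$. By \eqref{eq:mass}, we can fix $\fe$ and $\fe'$ at no cost. Fix also the class representatives $\ft,\ft'$ of $\fm,\fm'$. For every ideal $\fm$, choose $\alpha_\fm\in K^\times$ such that $\fm/\alpha_\fm$ is its class representative and $|\rho(\alpha_\fm)|\asymp\Nm\fm^{1/n}$ for all $\rho$.

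Since $\chi\neq1$, the subtracted term in $\cC$ vanishes. We insert \eqref{eq:convolution}, and put $\theta=j/(\alpha_\fm\alpha_{\fm'})$. Then $j$ is a non-zero element of $([\fa,\fb]\ft\ft')^{-1}$ in a fixed box of volume $O(\Delta MM')$. By \eqref{eq:count} it takes $O(\Delta X)$ values, which offsets the factor $1/(\Delta\Nm\fl)$. Fix $j$. This fixes the ideal $\theta\fl=j[\fa,\fb]\ft\ft'$, which has norm $O(D)$.

The weight $\upsilon(\Nm\fl/X)(X/\Nm\fl)W(\theta/r)$ is a function of $\alpha_\fm M^{-1/n}$ and $\alpha_{\fm'}(M')^{-1/n}$. These lie in a fixed compact subset of $K_\infty^\times$, near which the derivatives of the weight are bounded. So Fourier inversion separates the variables in it, at a bounded cost.

Next fix $\ff$ and $\ff'$. Write $\fm=\fm_0\fm_1$, where $\fm_1$ is now the product of the primes which divide $\fm$ exactly once and do not divide $\fs\ff\ff'\cdot\theta\fl$. Write $\fm'=\fm_0'\fm_1'$ in the same way. By regularity, $\Nm(\fm_0\fm_0')\ll P_0^{O(1)}$. We fix $\fm_0$ and $\fm_0'$, the components of $\chi$ away from $\fm_1$, and those of $\chi'$ away from $\fm_1'$.

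The factor $J_\fp$ is now fixed, except at primes which are allowed to divide $\fm_1\fm_1'$. At such a prime, \eqref{eq:J} shows that it is $p/(p-1)$ if $\fp\mid\fm_1\fm_1'$. If $\fp\nmid\fm_1\fm_1'$, it is $1-(p-1)^{-2}\neq0$ when $\fp\mid\fa$, and is absent otherwise. Thus $\prod J_\fp$ is a function of $\fm_1$ times a function of $\fm_1'$. So is $H$, apart from the condition $(\fm_1,\fm_1')=1$. By regularity these functions are $O(P_0^{O(1)})$. We are left with sums
\begin{equation}\label{eq:core}
\frac1{MM'}\sum_{\substack{(\fm,\chi),(\fm',\chi')\\(\fm_1,\fm_1')=1}}a(\fm,\chi)b(\fm',\chi')\,\overline{\chi(\alpha_{\fm'})\chi'(\alpha_\fm)},\qquad|a|,|b|\leq1.
\end{equation}

\emph{Step 3: finding two unmatched factors.} For each $\fp\notin S$ and each possible $\chi_\fp$, fix a representation $\chi_\fp=\chi_{\tau,\mathfrak P}$. Collecting the primes of $\fm_1$ by type, we encode $(\fm,\chi)$ by a tuple $(\fM_\tau)_\tau$ of simple ideals, with $\fm_1=\prod_\tau\Nm_{L_\tau/K}\fM_\tau$. We encode $(\fm',\chi')$ by $(\fM'_\tau)_\tau$ in the same way.

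Split all the norms $\Nm\fM_\tau$ and $\Nm\fM'_\tau$ into dyadic ranges. As the levels are below $2P$, on each side all but one of these norms are below $2P$. The remaining one is determined up to a bounded factor by $\Nm\fm\asymp M$ or $\Nm\fm'\asymp M'$. So only $O((\log P)^{2k})$ combinations of ranges occur. In each, the products of the sizes of the norms are $O(M)$ and $O(M')$.

Since the level of $(\fq,\chi)$ is at least $P$, for \emph{every} rational $\tau_0$ we have
\begin{equation}\label{eq:spread}
\prod_{\tau\neq\tau_0}\Nm\fM_\tau\gg PP_0^{-O(1)}\geq P^{2/3}.
\end{equation}
In particular $M\gg P^{2/3}$. As $I\leq P_0$, it follows that $\Nm\fm_1'\gg P^{1/2}$, so there is a type $\tau'$ with $\Nm\fM'_{\tau'}\gg P^{1/(2k)}$. At most one type is matched with $\tau'$, and that type is rational. So \eqref{eq:spread} provides a type $\tau$, not matched with $\tau'$, for which $\Nm\fM_\tau\gg P^{1/(2k)}$.

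Fix all the ideals except $\fM=\fM_\tau$ and $\fM'=\fM'_{\tau'}$. Put $\beta_\fM=\alpha_\fm/\alpha_\fn$, where $\fn=\fm/\Nm_{L_\tau/K}\fM$ is fixed, and define $\beta'_{\fM'}$ similarly. Then $\chi(\alpha_{\fm'})\chi'(\alpha_\fm)$ is the kernel of Lemma \ref{lem:bilinear}, multiplied by a function of $\fM$ and a function of $\fM'$, both of modulus $1$. Applying that lemma and summing trivially over the other ideals, we find that \eqref{eq:core} is
\[
\ll(\log P)^{2k}P^{-1/(2k(2k+3))}.
\]
For small $c_0$, this outweighs the loss in Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:overlap}]
Take the geometric mean of \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:third}, with weights $t_1$, $1-t_1-t_3$ and $t_3$. Fix $t_1>0$ with $(1-t_1)(2+\delta)>2$. If $t_3$ and $\eps$ were $0$, the result would be
\[
\varrho^{\vartheta+t_1/s}C^{(1-t_1)/s}D^{-(1-t_1)(2+\delta)/s}.
\]
We take $t_3>0$ small and $\eps$ much smaller, so that the exponent of $P$ is negative, and sum over $P_1,P_2$. This shows that there is $\eta\in(0,1)$, independent of $\kappa$, such that for every $\eps_1>0$,
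\[
\cZ\ll\varrho^{\vartheta+\eta}C^{1/s-\eta}D^{-2/s-\eta}I^{2\eps_1}.
\]

Put $x=\|f\|_1$ and $y=\|g\|_1$, which we may assume are positive. The densities $x/(M^2\Nm\fa)$ and $y/((M')^2\Nm\fb)$ are $O(1)$ and have product $\varrho$, and $C^{-1}\leq\Nm\fa/\Nm\fb\leq C$. Hence
\[
I^2\ll\frac C\varrho\cdot\frac{(x+y)^2}{xy}.
\]
Choose $\eps_1\leq\eta/2$ such that $\nu=\vartheta-\eps_1>\frac12$. Since $G^{1-\vartheta}\asymp X^{2/s}C^{-1/s}$, we obtain
\begin{equation}\label{eq:model}
H\cC_X(f,g)\ll\Delta X^{2/s}D^{-2/s-\eta}C^{-\eta/2}\,\Upsilon(x,y).
\end{equation}

Each dyadic $M$ interacts with $O(1)$ dyadic $M'$, and conversely. So by Cauchy--Schwarz and $\nu>\frac12$, \eqref{eq:model} holds without the restrictions on $\Nm\fm$ and $\Nm\fm'$. Lemma \ref{lem:structure} with $\beta=\eta/4$ now gives
\[
\|\cC_X\|\ll\Delta^{1-2/s}\min\big((\Delta X)^{2/s},(\Delta X)^{-\eta}\big),
\]
uniformly in $\mathfrak N$. We sum over $X$ and use $\Upsilon(x,y)\leq(x+y)^{2\vartheta}$.
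\end{proof}

\section{Proving Theorem \ref{thm:main}}\label{sec:mainproof}

We keep $s$ and $\vartheta$ as in \S\ref{sec:overlap}, and turn Theorem \ref{thm:overlap} into a variance bound. No zero-one law is needed.

Let $f$ be finitely supported and $k$-invariant, with $|f|\leq1$. For $h\in\fD^{-1}$, put $\widehat f(h)=\sum_\gamma f(\gamma)e(-\Tr h\gamma)$. With $g(\gamma)=\overline{f(-\gamma)}$, Poisson summation gives
\[
|r|\sum_{0\neq h\in\fD^{-1}}\widehat W(rh)|\widehat f(h)|^2=W(0)\sum_\gamma|f(\gamma)|^2+\cC(f,g).
\]
Taking $r=1/r'$ in Theorem \ref{thm:overlap}, we deduce that for all $r'\in\R_{>0}^\Sigma$,
\begin{equation}\label{eq:fourier}
\sum_{0\neq h\in\fD^{-1}\cap\Ball(r')}|\widehat f(h)|^2\ll|r'|\,\|f\|_1+|r'|^{2-2\vartheta}\|f\|_1^{2\vartheta}.
\end{equation}

From now on we ignore those $\gamma$ with $|\PSI(\gamma)|=0$, since their boxes cover a null set. For $0<\eta\leq\frac12$, let $\phi_\rho^\pm$ be the indicator function of the ball of radius $1\pm\eta$ in $K_\rho$, convolved with a fixed smooth radial probability density rescaled to the ball of radius $\eta$. The indicator function of the unit ball lies between $\phi_\rho^-$ and $\phi_\rho^+$. For a finitely supported $k$-invariant $c:\Gamma\to[0,1]$, put
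\[
Z_c^\pm(\x)=\sum_{\gamma\in K}c(\gamma)\prod_\rho\phi_\rho^\pm\Big(\frac{x_\rho-\rho(\gamma)}{\psi_\rho(\gamma)}\Big),\qquad v=\sum_{\gamma\in\Gamma}c(\gamma)\lambda(\Ball(\PSI(\gamma))).
\]

\begin{lemma}\label{lem:variance}
On $D_K$, the function $Z_c^\pm$ has mean $(1\pm\eta)^nv$ and variance
\[
O\big((\log\eta^{-1})^{2n}(v+v^{2\vartheta})\big).
\]
\end{lemma}

\begin{proof}
The mean is clear. By Parseval's identity, the variance is a constant multiple of
\[
\sum_{0\neq h\in\fD^{-1}}\Big|\sum_{\gamma\in\Gamma}c(\gamma)|\PSI(\gamma)|e(-\Tr h\gamma)\prod_\rho\widehat{\phi_\rho^\pm}\big(\psi_\rho(\gamma)|\rho(h)|\big)\Big|^2.
\]
By the usual bounds for the Fourier transform of an interval or disc, $\widehat{\phi_\rho^\pm}(u)$ and its derivative are $O((1+u)^{-(d_\rho+1)/2}(1+\eta u)^{-1})$. Apply a smooth cut-off, and use the inequality $\|\widehat F\|_1\ll(\|F\|_2\|F'\|_2)^{1/2}$ in the variable $\log u$. For $y\leq u\leq4y$, this gives
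\begin{equation}\label{eq:mellin}
\widehat{\phi_\rho^\pm}(u)=\int_\R m_y(t)u^{it}\,dt,\qquad\int_\R|m_y(t)|\,dt\ll(1+y)^{-d_\rho/2}(1+\eta y)^{-1}.
\end{equation}

Let $r,r'$ be vectors with dyadic entries. Consider the $\gamma$ with $r_\rho\leq\psi_\rho(\gamma)<2r_\rho$ and the $h$ with $r'_\rho\leq|\rho(h)|<2r'_\rho$ for all $\rho$. Let $v_r$ be the contribution of these $\gamma$ to $v$, and put $y_\rho=r_\rho r'_\rho$. We separate $\gamma$ from $h$ by \eqref{eq:mellin}, and apply \eqref{eq:fourier} with $\|f\|_1\ll v_r/|r|$. The sum over these $\gamma$ then has $\ell^2$-norm over these $h$ at most a constant times
\[
\frac{|y|^{1/2}v_r^{1/2}+|y|^{1-\vartheta}v_r^\vartheta}{\prod_\rho(1+y_\rho)^{d_\rho/2}(1+\eta y_\rho)}\leq(v_r^{1/2}+v_r^\vartheta)\prod_\rho\frac{\min(1,y_\rho^{1-\vartheta})}{1+\eta y_\rho}.
\]
The sum of the last product over all dyadic $y$ is $O((\log\eta^{-1})^n)$. The lemma follows from Young's convolution inequality, since $\sum_r(v_r+v_r^{2\vartheta})\leq v+v^{2\vartheta}$.
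\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $V(R)$ is bounded, we apply the Borel--Cantelli lemma. Otherwise we use the standard dyadic argument (see Chapter 1 of \cite{Harman}).

Let $c_{V(R)}$ be the indicator function of $\Nm(\dnm\gamma)\leq R$, let $c_0=0$, and interpolate linearly to define $c_u$ for all $u\geq0$. These functions are $k$-invariant and increase with $u$, and $c=c_u$ has $v=u$.

For $L\in\N$, take $\eta=2^{-L}$. For an integer $u\leq2^L$, the interval $(0,u]$ is a disjoint union of at most $L+1$ intervals of the form $(j2^l,(j+1)2^l]$. Applying Lemma \ref{lem:variance} to the increments of $c_u$ over all such intervals in $(0,2^L]$, and using Cauchy--Schwarz, we get
\[
\int_{D_K}\max_{u\in\N,\ u\leq2^L}\big|Z^\pm_{c_u}-(1\pm\eta)^nu\big|^2\,d\lambda\ll L^{2n+2}2^{2\vartheta L}.
\]
By the Borel--Cantelli lemma, for almost every $\x$ and all large $L$ we therefore have $Z_{c_u}^\pm(\x)=u+O(L^{n+2}2^{\vartheta L})$ for all these $u$.

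Now $Z(\x,R)$ lies between $Z^-_{c_u}(\x)$ and $Z^+_{c_{u+1}}(\x)$, where $u=\lfloor V(R)\rfloor$. Taking the least $L$ with $2^L\geq u+1$ gives $Z(\x,R)=V(R)+O(V(R)^{\vartheta+\eps})$. Letting $\vartheta$ decrease to $\vartheta_k$ along a sequence proves \eqref{eq:asymptotic}, and hence $\lambda(\App)=1$. Under the Lindel\"of hypothesis, Lemma \ref{lem:moment} holds for all $s>4$, so the same proof gives the exponent $\frac34$.
\end{proof}

\section{Proving Theorem \ref{thm:sharp}}\label{sec:sharp}

All the examples are assembled from finite stages in the same way. Suppose we are given finite sets $I_j\subset\Gamma\setminus\{0\}$ and boxes $B_j=\Ball(r_j)$. Let $Z_j(\x)$ count the $\gamma\in K$ lying over $I_j$ with $\x-\gamma\in B_j$. Let $N_j$ be a high power of a positive integer annihilating $I_j$. We put $\PSI(\gamma)=r_j/N_j$ when $N_j\gamma\in I_j$, and $\PSI=0$ elsewhere.

By taking the power high enough, we can make all denominators at stage $j$ have norms as large as we please, and in particular larger than those at earlier stages. Stage $j$ then adds $Z_j(N_j\x)$ to $Z$ and $\lambda(B_j)\#I_j$ to $V$. It is $k$-invariant if $I_j$ is a union of $k$-th power classes.

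Moreover, given sets $\mathcal E_j\subset K_\infty/\OK_K$ with $\sum\lambda(\mathcal E_j)=\infty$, we can arrange that almost every $\x$ has $N_j\x\in\mathcal E_j$ infinitely often. Indeed, multiplication by an integer greater than $1$ is mixing. So for large $N_j$, this event has conditional measure at least $\lambda(\mathcal E_j)/2$ on each non-null atom of the algebra generated by the earlier events.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) For large $Q$, there are $\asymp Q/\log Q$ primes $\fp\nmid\fD$ with $Q<p\leq2Q$ and $p\equiv1\pmod k$, by Chebotarev's theorem. For each, $\Gamma_\fp$ consists of $k$ classes. Since a Gauss sum has modulus $\sqrt p$, one of these classes, say $O_\fp$, has $|\widehat{1_{O_\fp}}(1)|\geq\sqrt p/k$. Keep at least a quarter of the primes, so that these numbers lie in a single quadrant, and let $I$ be the union of the corresponding classes. Then
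\begin{equation}\label{eq:bias}
\#I\asymp Q^2/\log Q,\qquad|\widehat{1_I}(1)|\gg Q^{3/2}/\log Q.
\end{equation}
Given a box $B$, let $F$ be the counting function of $I$ and $B$, minus its mean. Its Fourier coefficient at $h\neq0$ is $\widehat{1_B}(h)\widehat{1_I}(h)$.

First fix a small box $B$, so that $\widehat{1_B}(1)\neq0$. Then $\|F\|_1\gg Q^{3/2}/\log Q$, norms now being taken over $D_K$. On the other hand, $|\widehat{1_{O_\fp}}(h)|\leq\sqrt p$ unless $h\in\fp\fD^{-1}$, and \eqref{eq:count} gives
\[
\sum_{0\neq h\in\fp\fD^{-1}}|\widehat{1_B}(h)|^2\ll1/p.
\]
So each prime contributes $O(\sqrt Q)$ to $\|F\|_2$, and $\|F\|_2\ll Q^{3/2}/\log Q$. Hence $|F|\gg Q^{3/2}/\log Q$ on a set $\mathcal E$ of measure $\gg1$. Use these $I$, $B$ and $\mathcal E$ as stages, for a rapidly increasing sequence of $Q$. For almost every $\x$, there are infinitely many stages across which $Z-V$ changes by $\gg Q^{3/2}/\log Q$, while $V\ll Q^2/\log Q$. This proves the first assertion.

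Now let $k=2$, and give $B$ the radii $cQ^{-1/n}$, with $c$ a small constant. The bound on the volumes of the boxes then holds. Put
\[
\Theta(\x)=\sum_ue(\Tr u^2\x),
\]
where $u$ runs over the non-zero elements of $\OK_K$ with all $|\rho(u)|\leq Q^{1/(2n)}$. These $u$ are prime to all our $\fp$, so $\widehat{1_I}(u^2)=\widehat{1_I}(1)$. Also $\widehat{1_B}(u^2)$ is positive and $\gg1/Q$. By \eqref{eq:bias}, we get $|\int F\overline\Theta\,d\lambda|\gg Q/\log Q$.

The divisor bound gives $\|\Theta\|_4\ll Q^{1/4+\eps}$, so $\|F\|_{4/3}\gg Q^{3/4-\eps}$. Lemma \ref{lem:variance} with $\eta=1/Q$ gives $\|F\|_2\ll Q^{3/4+\eps}$. So $|F|\geq Q^{3/4-o(1)}$ on a set $\mathcal E$ of measure $Q^{-o(1)}$. We use each $Q$ for $\lceil1/\lambda(\mathcal E)\rceil$ consecutive stages. These add $Q^{1+o(1)}$ to $V$, and we conclude as before.

(ii) Let $B_j$ have volume $2^{-j}$, and let $I_j$ consist of $2^j$ non-zero elements of $\Gamma$ having representatives in $B_j$. If the positive integer $m$ annihilates $I_j$, then each of these elements is a $k_j$-th power class by itself, where $k_j=\Phi(m\OK_K)$. Take $N_j$ so large that $k_j\leq k(\Nm\fn)$ for all denominators $\fn$ at stage $j$. Each stage adds $1$ to $V$, but covers a set of measure at most $2^{n-j}$. So $V(R)\to\infty$, while $\lambda(\App)=0$ by the Borel--Cantelli lemma.
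\end{proof}

\end{document}
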